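\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Remark}[Definition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}

\begin{document}

\title[Functions operating on restrictions of tensor algebras]{Functions operating on restrictions of tensor algebras and the dichotomy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the dichotomy problem for the tensor algebra $V(X,Y)=C(X)\widehat\otimes C(Y)$ of two compact metrizable spaces. Every closed subset of $X\times Y$ is a set of interpolation or a set of analyticity if and only if $X$ or $Y$ is countable. Thus Bourgain's dichotomy theorem for discrete spaces does not extend to the Cantor set.

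We also construct restriction algebras $V(E)$ with a prescribed symbolic calculus. In particular, every Gevrey class is exactly the class of functions operating in some $V(E)$.
\end{abstract}
\maketitle

\section{Introduction}

By the Wiener--L\'evy theorem, analytic functions operate by composition in the algebra $A(\T)$ of absolutely convergent Fourier series. Katznelson \cite{Ka58} proved that no other functions do, and Helson, Kahane, Katznelson and Rudin \cite{HKKR} extended this converse to other abelian groups. Varopoulos \cite{Va67} found the same phenomenon in the tensor algebra $V(X,Y)=C(X)\widehat\otimes C(Y)$ of two Cantor sets.

For a closed set $E\subset X\times Y$, let $V(E)$ be the algebra of restrictions to $E$ of the functions in $V(X,Y)$. See Section 2 for the norms. When $E$ is thin, more functions may operate.

\begin{Definition}
A complex function $F$ on an open interval $I$ operates in $V(E)$ if $F\circ f\in V(E)$ for every $f\in V(E)$ with values in $I$. We call $E$ a set of interpolation if $V(E)=C(E)$. We call it a set of analyticity if every function on $(-1,1)$ that operates in $V(E)$ is real analytic.
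\end{Definition}

\begin{Remark}
These are the two extreme cases. On a set of interpolation all continuous functions operate, and real analytic functions operate on every set.
\end{Remark}

The dichotomy problem asks whether every closed set is of one of these two kinds. It goes back to Katznelson's conjecture for restrictions of Fourier algebras, see \cite[p.~112]{KK}, \cite{GM} and \cite[Section 6]{Kah}.

We recall what is known. Katznelson \cite{Ka60} showed that a self-adjoint Banach function algebra in which $\sqrt{|t|}$ operates consists of all continuous functions. Katznelson and Malliavin \cite{KM} verified the conjecture for certain random sets. Zafran \cite{Za} and Pisier \cite{Pi79} constructed homogeneous Banach algebras strictly between $A(\T)$ and $C(\T)$ in which non-analytic functions operate, but their constructions do not produce restriction algebras. For tensor algebras the principal result is due to Bourgain \cite{Bo}: the dichotomy holds for all subsets of a product of two \emph{discrete} spaces. His theorem detects analyticity through finite subsets, and to our knowledge the problem for compact spaces has remained open. We give the following answer.

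\begin{Theorem}\label{main}
Let $X$ and $Y$ be compact metrizable spaces.
\begin{enumerate}
\item If $X$ or $Y$ is countable, then every closed subset of $X\times Y$ is a set of interpolation or a set of analyticity.
\item If both are uncountable, then there is a closed set $E\subset X\times Y$ such that $V(E)\ne C(E)$ and every $C^3$ function operates in $V(E)$.
\end{enumerate}
\end{Theorem}

This raises the question of which intermediate classes of functions can occur. The relevant quantity is
\[
N_E(R)=\sup\{\|e^{if}\|_{V(E)}:\ f\text{ real},\ \|f\|_{V(E)}\le R\}\le e^R .
\]
In Theorem \ref{growth} we show that, up to constants, $\log N_E(R)$ can be any concave function between $\log(1+R)$ and $R$. In Theorem \ref{periodic} we determine, under a mild regularity condition, the periodic functions that operate on the resulting sets. Recall that a smooth function belongs to the Gevrey class $G^s$ if $|F^{(n)}|\le A^{n+1}(n!)^s$ on each compact set, with $A$ depending on the set. Write $D=\{-1,1\}^{\mathbb N}$ for the Cantor set.

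\begin{Theorem}\label{gevrey}
For every $s>1$ there is a closed set $E\subset D\times D$ such that a function on $(-1,1)$ operates in $V(E)$ if and only if it belongs to $G^s$.
\end{Theorem}

The same follows for quotients of $A(\T)$, see Corollary \ref{circle}. Gevrey classes were known to give the symbolic calculus of the algebras of $p$-summable Fourier series with $0<p<1$, which are not Banach algebras \cite{Ma,RS}.

Our sets are built by successively adjoining coordinates $z_j$ to the first variable and $w_j$ to the second. At each stage we require a sum $\sum z_jw_j$ to be a small multiple of a given function of the earlier coordinates. This forces that function to have a moderate norm in $V(E)$. The difficulty is to show that infinitely many such relations, each using the earlier ones, do not make all norms small. We do this in Section 3 with an entropy estimate that is independent of the number of stages.

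That estimate borrows from communication complexity. Our partitions of unity by product functions are the pseudotranscripts of M.~and V.~Prabhakaran \cite{PP}, and our entropy is a pointwise form of internal information cost. The passage from information cost to a tensor norm is a version of the discrepancy bound of Braverman and Weinstein \cite{BW}. The principle that weak correlations are expensive to detect appears, for a fixed correlation, in \cite{HLPS}. The new point is Lemma \ref{onestep}, which allows the correlation to depend on the past.

\section{Tensor algebras}

In this section we fix the notation and state the known results that we use. The letters $C$ and $c$ denote positive absolute constants, except when $c$ is an index.

For compact metrizable $X$ and $Y$, the algebra $V(X,Y)$ consists of the functions $h=\sum_j f_j\otimes g_j$ with $f_j\in C(X)$, $g_j\in C(Y)$ and $\sum_j\|f_j\|_\infty\|g_j\|_\infty<\infty$. The norm $\|h\|_V$ is the infimum of these sums, and $V(E)$ carries the quotient norm. By Tietze's theorem, $V(E)$ does not change if $X\times Y$ is replaced by a closed rectangle containing $E$.

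For a complex measure $\sigma$ on $X\times Y$ we write $\sigma(h)=\int h\,d\sigma$ and denote the total variation by $\|\sigma\|$. We put
\[
\|\sigma\|_*=\sup\{|\sigma(f\otimes g)|:\ \|f\|_\infty\le1,\ \|g\|_\infty\le 1\}.
\]
If $\sigma$ is carried by $E$, then
\begin{equation}\label{dual}
|\sigma(h)|\le\|\sigma\|_*\|h\|_{V(E)} .
\end{equation}
A \emph{sign} is a continuous function with values in $\{-1,1\}$. If $X$ and $Y$ are finite, taking real and imaginary parts and using convexity gives
\begin{equation}\label{signs}
\|\sigma\|_*\le 4\max\{|\sigma(\phi\otimes\psi)|:\ \phi,\psi\text{ signs}\}.
\end{equation}

\begin{Definition}
The rows of a function $h$ on $X\times Y$ are the distinct functions $h(x,\cdot)$, $x\in X$.
\end{Definition}

For example, any function of $n$ products of signs $\phi_j\otimes\psi_j$ has at most $2^n$ rows.

\begin{Lemma}\label{expand}
Let $E\subset D\times D$ be closed and let $f\in V(E)$ be real, with norm at most $R$, where $R>0$. Then on $E$ the function $f/(3R)$ is a countable convex combination of products of signs $\phi\otimes\psi$.
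\end{Lemma}

\begin{proof}
Take a representation of $f$ of total weight at most $3R/2$. Its real part is a representation by real functions, of total weight at most $3R$.

If $u\in C(D)$ is real and $|u|\le1$, there is a sign $\phi$ equal to $1$ on $\{u\ge1/3\}$ and to $-1$ on $\{u\le-1/3\}$. Then $|u-\phi/3|\le 2/3$. By iteration, $u$ is a countable convex combination of signs. Expand all the factors in this way. Finally add equal multiples of $1\otimes1$ and $(-1)\otimes1$ to make the total weight exactly $3R$.
\end{proof}

We need Grothendieck's inequality (see \cite{Pi12}) and the tensor powers of Beckner's two-point inequality \cite{Be}, in the following forms.

\begin{Theorem}[Grothendieck]\label{groth}
Let $X,Y$ be finite. If $\sum_j|u_j|^2\le1$ on $X$ and $\sum_j|v_j|^2\le1$ on $Y$, then $\|\sum_j u_j\otimes v_j\|_V\le2$.
\end{Theorem}

\begin{Theorem}[Beckner]\label{beck}
Let $1<p\le2$ and $\varepsilon=\sqrt{p-1}$. For complex functions $f,g$ on $\{-1,1\}^n$, with the uniform probability measure,
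\[
\Big|4^{-n}\sum_{z,w}f(z)g(w)\prod_{j=1}^n(1+i\varepsilon z_jw_j)\Big|\le\|f\|_p\|g\|_p .
\]
\end{Theorem}

We write $H(\pi|\nu)=\sum\pi\log(\pi/\nu)$ for relative entropy. We use its chain rule and Pinsker's inequality. For two laws on $\{-1,1\}$ with means $m$ and $m'$, the latter says that $H\ge\frac12(m-m')^2$.

The last result is used only for the first part of Theorem \ref{main}. For discrete spaces $I,J$ and $S\subset I\times J$, let $V_0(S)$ be the restriction of $c_0(I)\widehat\otimes c_0(J)$ to $S$. Call $S$ \emph{sparse} if there is a constant $k$ such that $|S\cap(A\times B)|\le k(|A|+|B|)$ for all finite $A$ and $B$.

\begin{Theorem}[Varopoulos \cite{Va69}, Bourgain \cite{Bo}]\label{discrete}
We have $V_0(S)=c_0(S)$ if and only if $S$ is sparse. If $S$ is not sparse, every function on $(-1,1)$ that operates in $V_0(S)$ is real analytic near $0$.
\end{Theorem}

\section{Weakly correlated extensions}

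Throughout this section $X$ and $Y$ are finite. A Markov kernel $K$ acts on functions by $h\mapsto Kh$ and on measures by $\sigma\mapsto\sigma K$, so that $(\sigma K)(h)=\sigma(Kh)$.

\begin{Definition}
Let $r\ge1$ be an integer and let $0<\rho\le 1/(100r)$. Let $\beta:X\times Y\to[-\rho,\rho]$ have at most $2^r$ rows. The Markov kernel that sends $(x,y)$ to $((x,z),(y,w))$ with probability
\[
\tfrac14\big(1+\beta(x,y)zw\big),\qquad z,w\in\{-1,1\},
\]
is called a step of type $(r,\rho)$. A chain is a finite, possibly empty, composition of steps.
\end{Definition}

The steps of a chain may have different types, and the function $\beta$ of a step may depend on all the coordinates adjoined before it. We prove two estimates, both independent of the length of the chain.

\begin{Proposition}\label{stable}
For every chain $K$ starting from $X\times Y$, every measure $\sigma$ on $X\times Y$ and every $L>0$,
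\[
\|\sigma K\|_*\le 8L^{-1}\|\sigma\|+8e^L\|\sigma\|_* .
\]
\end{Proposition}

\begin{Proposition}\label{fine}
Let $0<\lambda\le1$, $\delta>0$ and $p=(2+2\lambda)/(2+\lambda)$. Let $K$ be a chain starting from $X\times Y$ in which every step satisfies $\rho\le\delta$ or
\begin{equation}\label{tame}
\rho\, r\, e^{2\lambda r}\le 1/100 .
\end{equation}
Suppose that $|\sigma(f\otimes g)|\le\|f\|_{L^p(\mu)}\|g\|_{L^p(\mu')}$ for all $f,g$, where $\mu$ and $\mu'$ are probability measures on $X$ and $Y$. Then
\[
\|\sigma K\|_*\le 8+56\,\delta\|\sigma\| .
\]
\end{Proposition}

Both proofs use the following notion.

\begin{Definition}
A scheme on $X\times Y$ is a finite family of nonnegative functions $f_c,a_c$ on $X$ and $g_c,b_c$ on $Y$ such that, with $P_c=f_c\otimes g_c$,
\[
\sum_cP_c=1,\qquad\sum_ca_c\le1,\qquad\sum_cb_c\le1,
\]
and $a_c\otimes b_c>0$ wherever $P_c>0$. At such points we put
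\[
\ell_c=\log\frac{P_c}{\sqrt{a_c\otimes b_c}} .
\]
\end{Definition}

A term containing the factor $P_c$ is understood to be zero where $P_c=0$. Since $\sum_c\sqrt{a_c\otimes b_c}\le1$, Jensen's inequality gives
\begin{equation}\label{gibbs}
\sum_cP_c\ell_c\ge0 .
\end{equation}
The next lemma pulls a scheme back through one step without increasing this sum.

\begin{Lemma}\label{onestep}
Let $K$ be a step of type $(r,\rho)$. Let a scheme on the extended product be given, with functions $P'_c$ and $\ell'_c$, and put $\bar P_c=KP'_c$. Then there are functions $d_c\ge0$ on $X\times Y$ and a scheme on $X\times Y$, indexed by pairs $(c,j)$ with $j\in\{+,-\}\cup J_c$, such that for every $c$:
\begin{enumerate}
\item[(i)] $\sum_jP_{cj}=\bar P_c$;
\item[(ii)] $\sum_jP_{cj}\ell_{cj}+\frac1{10}\bar P_cd_c\le K(P'_c\ell'_c)$;
\item[(iii)] $\sum_{j\in J_c}P_{cj}\le2\rho\bar P_cd_c$;
\item[(iv)] $\sum_{j=\pm}P_{cj}e^{\lambda\ell_{cj}}\le K(P'_ce^{\lambda\ell'_c})$ for $0<\lambda\le1$. If \eqref{tame} holds, this remains true with the sum taken over all $j$.
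\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $c$ and omit it from the notation. Write the factors of $P'$ as
\[
f'(x,z)=f(x)(1+u(x)z),\qquad g'(y,w)=g(y)(1+v(y)w),
\]
with $f,g\ge0$ and $|u|,|v|\le1$. Let $a(x)$ and $b(y)$ be the averages of $a'(x,z)$ and $b'(y,w)$ over $z$ and $w$. Put
\[
\Delta=1+\beta uv,\qquad d=u^2+v^2 .
\]
Then $\bar P=fg\Delta$.

\emph{The new scheme.} Put $s=\sqrt\rho\,|u|$ and $t=\sqrt\rho\,|v|$. Partition $X$ according to the row of $\beta$ and according to whether $u\ge0$. Let $J$ be the set of classes, so that $|J|\le2^{r+1}$. Define
\begin{align*}
q_\pm&=\tfrac12(1\pm s)(1\mp t),&\alpha_\pm&=\tfrac12(1-s^2),&\gamma_\pm&=\tfrac12(1-t^2),\\
q_j&=1_j(x)(st+\beta uv),&\alpha_j&=1_j(x)s^2,&\gamma_j&=2^{-r-1}t^2\quad(j\in J).
\end{align*}
On a class $j$ we have $\beta(x,y)=\beta_j(y)$ and $u=\epsilon_j|u|$ with a constant $\epsilon_j=\pm1$. Hence
\[
q_j=\big(1_j|u|\big)\otimes\big(\rho|v|+\epsilon_j\beta_jv\big)\qquad(j\in J).
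\]
So each $q_j$, including $q_\pm$, is a product of nonnegative functions of $x$ and of $y$. Since $q_++q_-=1-st$, summing over all $j$ gives
\[
\sum_j q_j=\Delta,\qquad\sum_j\alpha_j=1,\qquad\sum_j\gamma_j\le1 .
\]
We give the index $(c,j)$ the product $P_j=fgq_j$ and the weights $a\alpha_j$ and $b\gamma_j$. These weights are positive wherever $P_j$ is. As $c$ varies we obtain a scheme satisfying (i).

Now fix $(x,y)$. If $\bar P=0$, every term in (ii)--(iv) vanishes. So assume $\bar P>0$ and put $\bar\ell=\log(\bar P/\sqrt{ab})$.

\emph{The gain from averaging.} Let $\nu(z,w)=\frac14(1+\beta zw)$ and $\pi=\nu P'/\bar P$. The marginals of $\nu$ are uniform, so $\nu a'/a$ and $\nu b'/b$ are probability measures, as is $\pi$. From the definitions,
\[
2\Big(\sum_{z,w}\pi\ell'-\bar\ell\Big)=H(\pi\,|\,\nu a'/a)+H(\pi\,|\,\nu b'/b).
\]
Given $z$, the mean of $w$ is $m=\beta z$ under $\nu a'/a$, and it is $(m+v)/(1+mv)$ under $\pi$. These means differ by
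\[
\frac{|v|(1-m^2)}{1+mv}\ge(1-\rho)|v| .
\]
By the chain rule and Pinsker's inequality, the first entropy is at least $\frac12(1-\rho)^2v^2\ge\frac25v^2$. In the same way the second is at least $\frac25u^2$. Thus $\sum\pi\ell'\ge\bar\ell+d/5$. With Jensen's inequality, this gives
\begin{equation}\label{gain}
K(P'\ell')\ge\bar P\Big(\bar\ell+\frac d5\Big),\qquad
K(P'e^{\lambda\ell'})\ge\bar Pe^{\lambda\bar\ell}\Big(1+\frac{\lambda d}5\Big).
\end{equation}

\emph{The loss from splitting.} Put $\theta_j=q_j/\Delta$ and, if $\theta_j>0$, put $\omega_j=\log(\theta_j/\sqrt{\alpha_j\gamma_j})$. Then
\[
\sum_j\theta_j=1,\qquad P_j=\bar P\theta_j,\qquad\ell_j=\bar\ell+\omega_j .
\]
Let $\kappa=s^2+t^2=\rho d$. We have $\kappa\le1/50$ and $\Delta\ge1-st\ge1-\kappa/2$.

Among the classes in $J$, only the one containing $x$ can contribute. Denote it by $*$. Since $q_*\le2st$,
\begin{equation}\label{rare}
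\theta_*\le2\kappa,\qquad e^{\omega_*}\le 2\cdot2^{(r+1)/2}/\Delta\le e^{2r}.
\end{equation}
The first inequality proves (iii). For the other two indices,
\[
\sum_{j=\pm}\theta_je^{\omega_j}
=\frac{(1-st)^2+(s-t)^2}{\Delta^2\sqrt{(1-s^2)(1-t^2)}}
\le\frac{1+\kappa/(1-\kappa)}{\sqrt{1-\kappa}}\le1+2\kappa .
\]
As $\theta_++\theta_-\ge1-2\kappa$, it follows that
\begin{equation}\label{common}
\sum_{j=\pm}\theta_j(e^{\omega_j}-1)\le4\kappa .
\end{equation}
Using $\omega\le e^\omega-1$, we obtain from \eqref{rare} and \eqref{common} that
\[
\sum_j\theta_j\omega_j\le4\kappa+4r\kappa\le8r\rho d\le d/10 .
\]
Together with \eqref{gain}, this proves (ii).

Finally, $e^{\lambda\omega}-1\le\lambda(e^\omega-1)$ by convexity, and $e^{2\lambda r}-1\le2\lambda re^{2\lambda r}$. Therefore
\[
\sum_{j=\pm}\theta_je^{\lambda\omega_j}\le\theta_++\theta_-+4\lambda\rho d,\qquad
\theta_*e^{\lambda\omega_*}\le\theta_*+4\lambda d\,\rho re^{2\lambda r}.
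\]
The first bound is at most $1+\lambda d/5$. Under \eqref{tame}, so is the sum of the two bounds. Now (iv) follows from \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
Let $\phi,\psi$ be signs on the two sets at the end of the chain. For $c=(c_1,c_2)\in\{-1,1\}^2$ put
\[
f_c=1_{\{\phi=c_1\}},\quad g_c=1_{\{\psi=c_2\}},\quad a_c=f_c/2,\quad b_c=g_c/2 .
\]
This is a scheme with $\ell_c=\log2$, and $\phi\otimes\psi=\sum_c c_1c_2P_c$. Apply Lemma \ref{onestep} to the steps of $K$, from the last to the first. By (i) and (ii) we obtain a scheme on $X\times Y$ and numbers $\epsilon_c=\pm1$ with
\begin{equation}\label{pulled}
h:=K(\phi\otimes\psi)=\sum_c\epsilon_cP_c,\qquad\sum_cP_c\ell_c\le\log2 .
\end{equation}
Discard the indices with $P_c\equiv0$. Set $a_c=0$ where $f_c=0$, and $b_c=0$ where $g_c=0$. Then $a_c$ and $f_c$ have the same support, and so have $b_c$ and $g_c$. We may thus write
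\[
P_c=\sqrt{a_c\otimes b_c}\;e^{\ell_c},\qquad\ell_c(x,y)=\xi_c(x)+\eta_c(y),
\]
with real functions $\xi_c,\eta_c$. Since $|\ell|e^{\ell}\le1/e$ for $\ell\le0$, the negative terms of $\sum P_c\ell_c$ add up to at least $-1/e$. By \eqref{pulled}, the positive terms add up to at most $2$.

Now put
\[
h_L=\sum_c\epsilon_c\sqrt{a_c\otimes b_c}\;e^{L-|\ell_c-L|}.
\]
The last factor equals $e^{\ell_c}$ if $\ell_c\le L$, and it lies between $0$ and $e^{\ell_c}$ otherwise. Hence at every point
\[
|h-h_L|\le\sum_{c:\ \ell_c>L}P_c\le2/L .
\]
Since $e^{-|\ell|}$ is the Fourier transform of the Cauchy distribution,
\[
h_L=e^L\int_\R e^{-i\tau L}\sum_c\big(\epsilon_c\sqrt{a_c}\,e^{i\tau\xi_c}\big)\otimes\big(\sqrt{b_c}\,e^{i\tau\eta_c}\big)\frac{d\tau}{\pi(1+\tau^2)} .
\]
Theorem \ref{groth} gives $\|h_L\|_V\le2e^L$. Thus $|\sigma(h)|\le2\|\sigma\|/L+2e^L\|\sigma\|_*$, and \eqref{signs} finishes the proof.
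\end{proof}

\begin{proof}[Proof of Proposition \ref{fine}]
We construct the same schemes, and mark some of their indices. Initially no index is marked. At a step, we mark $(c,j)$ if $c$ was marked, or if $j\in J_c$ and the step violates \eqref{tame}. We claim that each of the successive schemes satisfies
\begin{equation}\label{invariants}
\sum_{c\text{ unmarked}}P_ce^{\lambda\ell_c}\le2,\qquad
\sum_cP_c\ell_c+\frac1{20\delta}\sum_{c\text{ marked}}P_c\le\log2 .
\end{equation}
Both hold initially, and the first is preserved by (iv). A step that violates \eqref{tame} has $\rho\le\delta$. By (iii), the mass that it newly marks is at most $2\delta\sum_c\bar P_cd_c$. So the second inequality is preserved by (i) and (ii).

Consider the final scheme, normalised as after \eqref{pulled}. By \eqref{gibbs} and \eqref{invariants}, its marked products add up to at most $20\delta\log2\le14\delta$. For unmarked $c$ put
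\[
A_c=\int_{\{f_c>0\}}f_c^{1+\lambda}a_c^{-\lambda/2}\,d\mu,\qquad
B_c=\int_{\{g_c>0\}}g_c^{1+\lambda}b_c^{-\lambda/2}\,d\mu' .
\]
Integrating the first inequality of \eqref{invariants} against $\mu\otimes\mu'$ gives $\sum A_cB_c\le2$. Let $\vartheta=\lambda/(2+2\lambda)$. Since $1/p=1/(1+\lambda)+\vartheta$, H\"older's inequality gives
\[
\|f_c\|_{L^p(\mu)}\|g_c\|_{L^p(\mu')}\le(A_cB_c)^{1/(1+\lambda)}\mu(a_c)^\vartheta\mu'(b_c)^\vartheta .
\]
The three exponents on the right add up to $1$. By H\"older's inequality again, the sum of these quantities over unmarked $c$ is at most $2$. Hence $|\sigma(h)|\le2+14\delta\|\sigma\|$, and we conclude by \eqref{signs}.
\end{proof}

\section{Functions operating on $V(E)$}

In this section we construct the sets and determine their symbolic calculus.

\begin{Definition}
A gauge is a concave function $\Omega$ on $[0,\infty)$ such that $\log(1+R)\le\Omega(R)\le R$. It is regular if
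\[
\lim_{\eta\to0^+}\ \limsup_{R\to\infty}\frac{\Omega(\eta R)}{\Omega(R)}=0 .
\]
\end{Definition}

A gauge is continuous and increasing, and $\Omega(R)/R$ is nonincreasing.

\begin{Theorem}\label{growth}
For every gauge $\Omega$ there is a closed set $E=E_\Omega\subset D\times D$ such that
\[
c\,e^{\Omega(R)/10}\le N_E(R)\le Ce^{C\Omega(R)}\qquad(R\ge1).
\]
\end{Theorem}

\begin{Theorem}\label{periodic}
Let $\Omega$ be a regular gauge, and let $E_\Omega$ be the set constructed for Theorem \ref{growth}. A $2\pi$-periodic function $F:\R\to\C$ operates in $V(E_\Omega)$ if and only if it is continuous and, for some $A,a>0$,
\begin{equation}\label{decay}
|\widehat F(n)|\le Ae^{-a\Omega(|n|)}\qquad(n\in\mathbb Z).
\end{equation}
\end{Theorem}

We first draw the consequences.

\begin{proof}[Proof of Theorem \ref{gevrey}]
The function $\Omega(R)=s((1+R)^{1/s}-1)$ is a regular gauge. For it, \eqref{decay} is the usual description of the periodic functions in $G^s$. Let $E=E_\Omega$.

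Let $F\in G^s$ on $(-1,1)$, and let $f\in V(E)$ take its values in $(-1,1)$. Multiplying $F$ by a Gevrey cutoff, we find a periodic $G^s$ function that agrees with $F$ on the compact set $f(E)$. So $F\circ f\in V(E)$.

Conversely, suppose that $F$ operates and let $0<b<1$. The periodic function $\tau\mapsto F(b\sin\tau)$ operates too, so it belongs to $G^s$. Composing it with the analytic function $\arcsin(\cdot/b)$ shows that $F\in G^s$ on $(-b,b)$.
\end{proof}

\begin{Corollary}\label{circle}
For every $s>1$ there is a compact set $E\subset\T$ such that the functions on $(-1,1)$ operating in the restriction algebra $A(E)$ are exactly those in $G^s$.
\end{Corollary}

\begin{proof}
Let $H_1,H_2\subset\T$ be disjoint Cantor sets whose union is a Kronecker set. Varopoulos \cite{Va67} proved that addition is a homeomorphism of $H_1\times H_2$ onto $H_1+H_2$ which identifies $A(H_1+H_2)$ with $V(H_1,H_2)$. Take the image of the set in Theorem \ref{gevrey}.
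\end{proof}

\begin{Remark}
The gauge $\Omega(R)=\int_0^R d\tau/\log(e+\tau)$ is also regular. For it, \eqref{decay} defines a quasi-analytic class that is strictly larger than the analytic class.
\end{Remark}

We turn to the construction. Its basic ingredient is a measure that satisfies an exact identity, yet is close in the norm $\|\cdot\|_*$ to a measure produced by a chain.

Let $l\ge2$, $n=2^l$ and $m=n-1$. Identify $\{-1,1\}^l$ with $\{1,\dots,n\}$, and put $B=\{-1,1\}^l\times\{-1,1\}^n$. We write a point of $B\times B$ as $((I',z),(I,w))$.

For an odd integer $k$ with $|k|\le m/2$ we define two probability measures $\nu_k$ and $\nu_k^\circ$ on $B\times B$. Under both, $I'$, $I$ and $z$ are independent and uniform, and $w_j=z_j\xi_j$. Given $I',I,z$, the variable $\xi_I$ is uniform on $\{-1,1\}$ and independent of the other $\xi_j$. Under $\nu_k$, the other $\xi_j\in\{-1,1\}$ are independent with mean $k/m$. Under $\nu^\circ_k$, they are uniformly distributed subject to $\sum_{j\ne I}\xi_j=k$.

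\begin{Lemma}\label{gadget}
We have $\max_k\|\nu^\circ_k-\nu_k\|_*\to0$ as $l\to\infty$.
\end{Lemma}

\begin{proof}
Let $\beta=k/m$. Let $\kappa_q$ be the mean under $\nu_k^\circ$, given $I$, of a product of $q$ distinct variables $\xi_j$ with $j\ne I$. Let $|f|,|g|\le1$. After averaging over $I'$, we may assume that $f$ depends only on $z$. Expanding $f$ and $g_I=g(I,\cdot)$ in Walsh series gives
\[
(\nu_k^\circ-\nu_k)(f\otimes g)=\frac1n\sum_{I=1}^n\ \sum_{S\not\ni I}\widehat f(S)\,\widehat{g_I}(S)\big(\kappa_{|S|}-\beta^{|S|}\big).
\]
By the Cauchy--Schwarz inequality and Parseval's identity,
\begin{equation}\label{kraw}
\|\nu_k^\circ-\nu_k\|_*\le\max_{0\le q\le m}(1-q/n)^{1/2}\,|\kappa_q-\beta^q| .
\end{equation}
Fix an integer $q_0\ge1$ and let $l\to\infty$. Under $\nu_k^\circ$, any $2q_0$ of the $\xi_j$ with $j\neq I$ form a sample without replacement from $m$ signs of mean $\beta$. Their law therefore differs from the independent law by $o(1)$, uniformly in $k$. So the terms of \eqref{kraw} with $q\le q_0$ tend to zero. The terms with $q\ge m-q_0$ also tend to zero, because of the first factor.

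Now let $S\not\ni I$ have size $q$ with $q_0<q<m-q_0$. Choose $q_0$ disjoint pairs of indices, each with one member in $S$ and one outside $S\cup\{I\}$. On the event that some pair carries unequal signs, exchange the signs in the first such pair. This involution preserves the measure and reverses $\prod_{j\in S}\xi_j$. Hence $|\kappa_q|$ is at most the probability that every pair carries equal signs, that is,
\[
|\kappa_q|\le\Big(\frac{1+\beta^2}2\Big)^{q_0}+o(1)\le(5/8)^{q_0}+o(1).
\]
Also $|\beta|^q\le2^{-q_0}$. Since $q_0$ was arbitrary, the lemma follows.
\end{proof}

\noindent{\em The set $E$.} Fix a function $\Psi:[1,\infty)\to(0,\infty)$ such that
\begin{equation}\label{psi}
\Psi\text{ is nondecreasing},\qquad\Psi(r)/r\text{ is nonincreasing and at most }1,
\end{equation}
and put
\[
\rho(r)=\frac{e^{-\Psi(r)}}{100\,r}.
\]
There are countably many signs on $D\times D$, and each depends on finitely many coordinates. List them all, with repetitions, as $h_1,h_2,\dots$, so that $h_t$ depends only on the first $t-1$ coordinates of each variable. Let $r_t\ge1$ be the least integer such that $h_t$ has at most $2^{r_t}$ rows.

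Choose $l_t$ large, and let $n_t,m_t,B_t$ be the corresponding objects. We require that the maximum in Lemma \ref{gadget} be at most $2^{-t}e^{-2^t}$, and that there be an odd integer $k_t$ with
\[
\tfrac12\rho(r_t)\le k_t/m_t\le\rho(r_t).
\]
Let $D_0$ be a point, and put
\[
D_t=D_{t-1}\times B_t\times\{-1,1\}^t .
\]
We regard $D_t$ as the set of initial segments, of a certain length, of the points of $D$. Then $h_t$ is a function on $D_{t-1}\times D_{t-1}$.

Put $E_0=D_0\times D_0$. Let $E_t\subset D_t\times D_t$ consist of the points that extend some $(x,y)\in E_{t-1}$ and whose coordinates in $B_t\times B_t$ satisfy
\begin{equation}\label{relation}
\sum_{j\ne I}z_jw_j=k_th_t(x,y).
\end{equation}
No condition is placed on the last $t$ coordinates of either variable. Every point of $E_{t-1}$ has an extension in $E_t$. Let $E\subset D\times D$ be the closed set of points whose projections lie in $E_t$ for all $t$.

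\begin{Proposition}\label{upper}
For $R>0$ and $M\ge\max(1,R)$,
\[
N_E(R)\le CM\exp\big(C\Psi(M)+CR^2/M\big).
\]
\end{Proposition}

\begin{proof}
We first show that a locally constant function $h$ on $D\times D$ with at most $2^r$ rows, $r\ge1$ an integer, satisfies
\begin{equation}\label{rows}
\|h\|_{V(E)}\le8\|h\|_\infty/\rho(r).
\end{equation}
If $h$ is a sign, then $h=h_t$ for some $t$ with $r_t\le r$. The index $I$ belongs to the second variable, so the left side of \eqref{relation} is $\sum_{j=1}^{n_t}z_j\otimes(w_j1_{\{I\ne j\}})$. Thus $\|h\|_{V(E)}\le n_t/k_t\le4/\rho(r)$. If $h$ is real and $|h|\le1$, the formula
\[
h=\frac12\int_{-1}^1\operatorname{sgn}(h-\tau)\,d\tau
\]
expresses $h$ as a finite convex combination of signs with at most $2^r$ rows. Taking real and imaginary parts gives \eqref{rows}.

Now let $f$ be real with $\|f\|_{V(E)}\le R$. By Lemma \ref{expand}, $(1+if/M)^n$ is a countable convex combination of functions
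\[
\prod_{j=1}^n\Big(1+\frac{3iR}M\,\phi_j\otimes\psi_j\Big).
\]
Each has at most $2^n$ rows and has modulus $(1+9R^2/M^2)^{n/2}$. By \eqref{psi}, $\Psi(n+1)\le2\Psi(M)+n\Psi(M)/M$. Applying \eqref{rows} with $r=n+1$, we get
\[
\|(1+if/M)^n\|_{V(E)}\le800(n+1)e^{2\Psi(M)}e^{n\vartheta},\qquad
\vartheta=\frac{\Psi(M)}M+\frac{9R^2}{2M^2}\le6 .
\]
Since $e^{if}=e^{-M}\sum_{n\ge0}\frac{M^n}{n!}(1+if/M)^n$, it follows that
\[
\|e^{if}\|_{V(E)}\le800\,e^{2\Psi(M)}(1+Me^\vartheta)\exp\big(M(e^\vartheta-1)\big).
\]
It remains to note that $e^\vartheta-1\le e^6\vartheta$.
\end{proof}

For the lower bound we need measures on $E$. Let $Q_t$ be the Markov kernel from $D_{t-1}\times D_{t-1}$ to $D_t\times D_t$ that extends $(x,y)$ as follows. The coordinates in $B_t\times B_t$ have law $\nu^\circ_{k_th_t(x,y)}$, and the remaining new coordinates are independent and uniform. Then $Q_t$ takes measures on $E_{t-1}$ to measures on $E_t$.

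Define $K_t$ in the same way, with $\nu$ in place of $\nu^\circ$. This kernel is a chain of steps of type $(r_t,\rho(r_t))$. Indeed, the uniform coordinates are produced by steps with $\beta=0$. The pair $(z_j,w_j)$ is produced by the step with
\[
\beta=(k_t/m_t)\,h_t(x,y)\,1_{\{I\ne j\}},
\]
and this function has at most $2^{r_t}$ rows.

For a measure $\sigma$ on $E_{t_0}$, let $\widetilde\sigma$ be the measure on $D\times D$ whose projection on $D_T\times D_T$ is $\sigma Q_{t_0+1}\cdots Q_T$ for every $T>t_0$. It is carried by the points of $E$ that project into the support of $\sigma$.

\begin{Lemma}\label{hybrid}
We have
\[
\|\widetilde\sigma\|_*\le\sup_{T>t_0}\|\sigma K_{t_0+1}\cdots K_T\|_*+24\cdot2^{-t_0}\|\sigma\| .
\]
\end{Lemma}

\begin{proof}
Put $\tau_t=\sigma Q_{t_0+1}\cdots Q_{t-1}(Q_t-K_t)$. Then $\|\tau_t\|\le2\|\sigma\|$. Decomposing $\sigma Q_{t_0+1}\cdots Q_{t-1}$ into point masses and using the choice of $l_t$, we also have $\|\tau_t\|_*\le2^{-t}e^{-2^t}\|\sigma\|$. Now
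\[
\sigma Q_{t_0+1}\cdots Q_T=\sigma K_{t_0+1}\cdots K_T+\sum_{t=t_0+1}^T\tau_tK_{t+1}\cdots K_T .
\]
By Proposition \ref{stable} with $L=2^t$, the $t$-th term of the sum has $\|\cdot\|_*$ norm at most $24\cdot2^{-t}\|\sigma\|$. Since locally constant functions are dense in $C(D)$, the norm $\|\widetilde\sigma\|_*$ is the supremum of the norms of the projections of $\widetilde\sigma$. The lemma follows.
\end{proof}

\begin{Proposition}\label{lower}
Let $U$ be a clopen rectangle that meets $E$, and let $R>0$, $M\ge1$. There is a real locally constant function $f$ on $D\times D$ with $\|f\|_V\le R$ and
\[
\|e^{if}\|_{V(E\cap U)}\ge c\min\Big\{\exp\Big(\frac R{10}\sqrt{\Psi(M)/M}\Big),\ Me^{\Psi(M)}\Big\}.
\]
\end{Proposition}

\begin{proof}
Put $\lambda=\Psi(M)/(2M)$ and $\delta=\rho(M)$. If $r\le M$, then $2\lambda r\le\Psi(r)$, so a step of type $(r,\rho(r))$ satisfies \eqref{tame}. If $r>M$, then $\rho(r)\le\delta$. Thus Proposition \ref{fine} applies to all the chains $K_{t_0+1}\cdots K_T$. With $p$ as in that proposition, put
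\[
\varepsilon=\sqrt{p-1},\qquad n=\lfloor R/\varepsilon\rfloor,\qquad W=(1+\varepsilon^2)^{n/2}.
\]
Since $\varepsilon^2=\lambda/(2+\lambda)$ lies between $\Psi(M)/(6M)$ and $1$,
\begin{equation}\label{W}
W\ge e^{n\varepsilon^2/4}\ge e^{(R\varepsilon-1)/4}\ge c\exp\Big(\frac R{10}\sqrt{\Psi(M)/M}\Big).
\end{equation}

Choose $t_0>n$ so large that $24\cdot2^{-t_0}W\le1$ and that $U$ depends only on the coordinates in $D_{t_0-1}\times D_{t_0-1}$. Project a point of $E\cap U$ to $E_{t_0}$. Keep its coordinates fixed, except for the last $n$ of each variable, which we now call $z_j$ and $w_j$. This gives a copy of $\{-1,1\}^n\times\{-1,1\}^n$ inside $E_{t_0}$. Put
\[
f=-(\arctan\varepsilon)\sum_{j=1}^nz_jw_j,
\]
so that $\|f\|_V\le n\varepsilon\le R$. Let $\sigma$ be the measure on this copy with masses
\[
4^{-n}\prod_{j=1}^n(1+i\varepsilon z_jw_j)=4^{-n}We^{-if}.
\]
Then $\|\sigma\|=W$. By Theorem \ref{beck}, $\sigma$ satisfies the hypothesis of Proposition \ref{fine}, with $\mu$ and $\mu'$ uniform on the two cubes. Hence Lemma \ref{hybrid} gives $\|\widetilde\sigma\|_*\le9+56\delta W$.

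The measure $\widetilde\sigma$ is carried by $E\cap U$, and $\widetilde\sigma(e^{if})=W$. By \eqref{dual},
\[
\|e^{if}\|_{V(E\cap U)}\ge\frac W{9+56\delta W}\ge\frac1{65}\min\{W,1/\delta\}.
\]
With \eqref{W}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
The function $M(R)=R^2/\Omega(R)$ is continuous and strictly increasing, and $R\le M(R)\le R(1+R)$. It is therefore a bijection of $(0,\infty)$. Define $\Psi$ by $\Psi(M(R))=\Omega(R)$. Then
\[
\Psi(M(R))/M(R)=(\Omega(R)/R)^2,
\]
so \eqref{psi} holds. Let $E_\Omega$ be the set constructed from $\Psi$.

For $R\ge1$ and $M=M(R)$ we have
\[
\Psi(M)=R^2/M=R\sqrt{\Psi(M)/M}=\Omega(R),\qquad R\le M\le e^{2\Omega(R)}.
\]
The two bounds now follow from Propositions \ref{upper} and \ref{lower}.
\end{proof}

The necessity in Theorem \ref{periodic} is proved by the classical localisation and averaging argument of \cite{Ka58,HKKR}. This is why Proposition \ref{lower} was proved in every rectangle.

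\begin{proof}[Proof of Theorem \ref{periodic}]
Write $E=E_\Omega$. Suppose first that $F$ is continuous and satisfies \eqref{decay}. By regularity and Theorem \ref{growth}, there is $\eta>0$ with $N_E(\eta|n|)=O(e^{a\Omega(|n|)/2})$.

Given a real $f\in V(E)$, write $f=f_0+f_1$, where $f_0$ is real and locally constant and $\|f_1\|_{V(E)}\le\eta$. The functions $e^{inf_0}$ lie in a fixed finite dimensional space and have modulus one, so their norms are bounded. Hence
\[
\|\widehat F(n)e^{inf}\|_{V(E)}=O(e^{-a\Omega(|n|)/2}).
\]
Regularity also gives $\eta'\in(0,1)$ with $\Omega(\eta'R)\le\Omega(R)/2$ for large $R$. By iteration, $\Omega$ grows at least like a positive power. So the series $F\circ f=\sum_n\widehat F(n)e^{inf}$ converges absolutely in $V(E)$.

Conversely, suppose that $F$ operates. Let $x^{(t)}$ denote the last coordinate of the projection of $x\in D$ to $D_t$. The sets
\[
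U_k=\{(x,y):\ x^{(1)}=\dots=x^{(k-1)}=1,\ x^{(k)}=-1\}
\]
are disjoint clopen rectangles, and each meets $E$. Let $\tau,\tau_k$ be real numbers with $\sum|\tau_k-\tau|<\infty$, and let $f_k$ be real functions with $\sum\|f_k\|_V<\infty$. Here $k$ may run through any infinite set of indices. Then
\begin{equation}\label{glue}
f=\tau+\sum_k1_{U_k}(\tau_k-\tau+f_k)\in V(D,D).
\end{equation}
This function equals $\tau_k+f_k$ on $U_k$, and it equals $\tau$ outside these rectangles.

Take first $f_k=0$, and choose a point in each $E\cap U_k$. Every limit point of this sequence lies outside all the $U_k$. The continuity of $F\circ f$ on $E$ therefore gives $F(\tau_k)\to F(\tau)$. Every sequence tending to $\tau$ has a subsequence with $\sum|\tau_k-\tau|<\infty$, so $F$ is continuous.

Next we claim that for some $k$,
\begin{equation}\label{local}
\|F(\tau+g)\|_{V(E\cap U_k)}\le k
\end{equation}
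for all $\tau\in[0,2\pi]$ and all real $g$ with $\|g\|_V\le2^{-k}$. Otherwise, choose for every $k$ a pair $(\tau_k,f_k)$ violating \eqref{local}. Pass to a subsequence along which $\sum|\tau_k-\tau|<\infty$ for some $\tau$. The function \eqref{glue} then satisfies $\|F\circ f\|_{V(E)}>k$ for infinitely many $k$, which is impossible.

Fix such a $k$ and put $\eta=2^{-k}$. If $g$ is also locally constant, then
\[
\widehat F(n)e^{ing}=\frac1{2\pi}\int_0^{2\pi}F(\tau+g)e^{-in\tau}\,d\tau
\]
is an integral in a finite dimensional space. So \eqref{local} gives
\[
|\widehat F(n)|\,\|e^{ing}\|_{V(E\cap U_k)}\le k .
\]
For $R=\eta|n|\ge1$, take $g=f/n$, where $f$ is given by Proposition \ref{lower} with $U=U_k$ and $M=R^2/\Omega(R)$. We obtain $|\widehat F(n)|\le Cke^{-\Omega(\eta|n|)/10}$. By concavity $\Omega(\eta|n|)\ge\eta\Omega(|n|)$, and \eqref{decay} follows.
\end{proof}

\section{Application to the dichotomy problem}

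We now prove the two parts of Theorem \ref{main}.

\subsection{Two uncountable factors}

\begin{proof}[Proof of Theorem \ref{main}(2)]
An uncountable compact metrizable space contains a copy of $D$, so we may assume that $X=Y=D$. Construct $E$ with $\Psi\equiv1$. Proposition \ref{upper} with $M=R^2$, and Proposition \ref{lower} with $M=(R/(20\log R))^2$, give for large $R$
\begin{equation}\label{quadratic}
c\,\frac{R^2}{(\log R)^2}\le N_E(R)\le CR^2 .
\end{equation}
If $V(E)$ were equal to $C(E)$, the two norms would be equivalent and $N_E$ would be bounded. So $V(E)\ne C(E)$.

A periodic $C^3$ function satisfies $\sum n^2|\widehat F(n)|<\infty$, by the Cauchy--Schwarz inequality and Parseval's identity. By \eqref{quadratic}, such a function operates, whatever its period. Every $C^3$ function on an open interval agrees with a periodic one on a given compact subinterval, so it operates as well.
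\end{proof}

\subsection{One countable factor}

Here the problem reduces to Theorem \ref{discrete}. Sparseness refers only to the underlying sets.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $X$ be countable, and let $E\subset X\times Y$ be closed.

Suppose first that $E$ is sparse. By Theorem \ref{discrete} and the open mapping theorem, there is a constant $C_E$ such that
\begin{equation}\label{helson}
\|\sigma\|\le C_E\|\sigma\|_*
\end{equation}
for all finitely supported measures $\sigma$ on $E$. By duality, $V(E)=C(E)$ will follow once \eqref{helson} is known for all measures on $E$.

Since $X$ is countable, approximation in total variation allows us to assume that
\[
\sigma=\sum_{x\in A}\delta_x\otimes(\varphi_x\mu).
\]
Here $A$ is finite, $\mu$ is a probability measure on $Y$, and each $\varphi_x$ is $\mu$-integrable and vanishes outside $\{y:(x,y)\in E\}$. Then
\[
\|\sigma\|=\int\sum_{x\in A}|\varphi_x|\,d\mu,\qquad
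\|\sigma\|_*=\max_{|\zeta_x|\le1}\int\Big|\sum_{x\in A}\zeta_x\varphi_x\Big|\,d\mu .
\]
Replace $\mu$ by the empirical measures of an independent sample from $\mu$. This gives finitely supported measures $\sigma_n$ on $E$. By the strong law of large numbers, almost surely $\|\sigma_n\|\to\|\sigma\|$ and the second integral converges for a countable dense set of $\zeta$. These integrals are uniformly Lipschitz in $\zeta$, so $\|\sigma_n\|_*\to\|\sigma\|_*$ as well. This proves \eqref{helson}, and $E$ is a set of interpolation.

Now suppose that $E$ is not sparse. Finite unions of sparse sets are sparse. By compactness, there is $(x_0,y_0)\in E$ none of whose neighbourhoods meets $E$ in a sparse set. The sets $\{x\}\times Y$ and $X\times\{y\}$ are sparse. We can therefore choose inductively pairwise disjoint finite sets $A_k\subset X\setminus\{x_0\}$ and pairwise disjoint finite sets $B_k\subset Y\setminus\{y_0\}$, within distance $1/k$ of $x_0$ and $y_0$, such that
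\[
|E\cap(A_k\times B_k)|>k(|A_k|+|B_k|).
\]
Put $I=\bigcup A_k$, $J=\bigcup B_k$ and $S=\bigcup_k\big(E\cap(A_k\times B_k)\big)$. Then $S$ is not sparse, and $S^*=S\cup\{(x_0,y_0)\}$ is a compact subset of $E$. We claim that
\begin{equation}\label{unit}
V_0(S)=\{h|_S:\ h\in V(S^*),\ h(x_0,y_0)=0\}.
\end{equation}
The sets $I\cup\{x_0\}$ and $J\cup\{y_0\}$ are the one-point compactifications of the discrete spaces $I$ and $J$. Hence the right side of \eqref{unit} consists of the sums $h_0+u\otimes1+1\otimes v$ with $h_0\in V_0(S)$, $u\in c_0(I)$ and $v\in c_0(J)$. Let $\omega\in c_0(I)$ and $\omega'\in c_0(J)$ take the value $(\max_{A_k}|u|+1/k)^{1/2}$ on $A_k$ and $B_k$ respectively. On $S$ we have $u\otimes1=(u/\omega)\otimes\omega'\in V_0(S)$. The term $1\otimes v$ is treated in the same way, and \eqref{unit} follows.

Let $F$ on $(-1,1)$ operate in $V(E)$, and let $h\in V_0(S)$ take values in $(-1,1)$. By \eqref{unit}, $h$ extends to a real function $\widetilde h\in V(X,Y)$ vanishing at $(x_0,y_0)$. By compactness there are finitely many products $u_j\otimes v_j$, with values in $[0,1]$ and supported in $\{|\widetilde h|<1\}$, such that one of them equals $1$ at each point of $S^*$. Put $\chi=1-\prod_j(1-u_j\otimes v_j)$.

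The function $\chi\widetilde h$ takes values in $(-1,1)$ and agrees with $\widetilde h$ on $S^*$. Hence $F\circ(\chi\widetilde h)\in V(E)$, and \eqref{unit} gives $F\circ h-F(0)\in V_0(S)$. Thus $F-F(0)$ operates in $V_0(S)$. By Theorem \ref{discrete}, $F$ is real analytic near $0$. Applying this to $\tau\mapsto F(a+(1-|a|)\tau)$ for each $a\in(-1,1)$, we see that $F$ is real analytic on $(-1,1)$. So $E$ is a set of analyticity.
\end{proof}

\noindent{\bf Some open questions.}

1. The set in \eqref{quadratic} has essentially quadratic growth. Is there a closed set $E\subset D\times D$ with $V(E)\ne C(E)$ and $N_E(R)=O(R)$? Can all Lipschitz functions operate on a set that is not a set of interpolation?

2. For which non-metrizable compact spaces $X$ and $Y$ does the dichotomy hold? Our examples require a Cantor set in each factor.

\end{document}
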